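\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ini}{\mathrm{in}}

\begin{document}

\title[Boltzmann mixtures with disparate masses]{The Boltzmann equation for a mixture with disparate masses: global limit to a fluid carrying colliding Brownian particles}
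\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the multi-species Boltzmann equation on the three-dimensional torus for a light gas mixed with $N$ heavy species, when the Knudsen number $\eps$ and the mass ratio, of order $\eps^2$, vanish together. The only assumption on the initial data is that their entropy relative to the global equilibrium is $O(\eps^2)$, with an arbitrary constant. We prove that every sequence of renormalized solutions has a subsequence which converges, globally in time, to a solution of the incompressible Navier--Stokes equations coupled with $N$ Vlasov--Fokker--Planck--Boltzmann equations. The heavy species converge strongly, their mutual collisions may survive in the limit, and their friction and diffusion coefficients obey Einstein's relation. The limit has no defect measure and satisfies the free energy inequality. No smallness, regularity or pointwise bound is required, and all cutoff hard and Maxwellian potentials with continuous, almost everywhere positive angular part are covered.
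\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article derives a coupled fluid--kinetic model from the multi-species Boltzmann equation, for all times and for data of any size. Briant and Daus \cite{BD} constructed solutions of that equation near a global equilibrium, for species with different masses. Their constants depend on the masses, and their data are small in $L^1_vL^\infty_x$. Here we ask what a mixture does when its masses are very different and its data have only the physical bounds on mass, energy and entropy. The answer is that the light species becomes a viscous incompressible fluid. The heavy species become Brownian particles, which are carried by this fluid, act back on it and collide with one another.

We consider $N+1$ monatomic species with masses $\mathsf m_0,\dots,\mathsf m_N$ on the torus $\T^3=\R^3/\mathbb Z^3$. In the diffusive scaling, with Knudsen number $\eps$, their distribution functions solve
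\begin{equation}\label{BE}
\eps\partial_t\mathsf F_i+\xi\cdot\nabla_x\mathsf F_i=\frac1\eps\sum_{j=0}^NQ_{ij}(\mathsf F_i,\mathsf F_j),\qquad 0\le i\le N.
\end{equation}
The collision operators are
\[
Q_{ij}(F,G)(\xi)=\int_{\R^3\times\Sp}\big(F(\xi')G(\xi_*')-F(\xi)G(\xi_*)\big)B_{ij}(\xi-\xi_*,\sigma)\,d\xi_*d\sigma,
\]
where, with $z=\xi-\xi_*$,
\[
\xi'=\xi+\frac{\mathsf m_j}{\mathsf m_i+\mathsf m_j}(|z|\sigma-z),\qquad
\xi_*'=\xi_*-\frac{\mathsf m_i}{\mathsf m_i+\mathsf m_j}(|z|\sigma-z).
\]
The kernels $B_{ij}$ are homogeneous of degree $\gamma\in[0,1]$ in $z$. We write $Q_{ij}^+$ and $Q_{ij}^-$ for the gain and loss parts.

\subsection{The disparate mass regime and its motivation}

Fix $m_1,\dots,m_N>0$ and take
\[
\mathsf m_0=1,\qquad \mathsf m_i=m_i/\eps^2\quad(1\le i\le N).
\]
At unit temperature the heavy particles have speeds of order $\eps$, which is also the size of the bulk velocity in an incompressible flow. If their number density is of order $\eps^2$, they carry as much mass as the gas. We therefore set
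\[
\mathsf F_0(t,x,w)=f(t,x,w),\qquad \mathsf F_i(t,x,\xi)=\eps^{-1}F_i(t,x,\xi/\eps)\quad(1\le i\le N).
\]
Then \eqref{BE} becomes
\begin{equation}\label{scaled}
\left\{
\begin{aligned}
\eps\partial_tf+w\cdot\nabla_xf&=\frac1\eps Q_{00}(f,f)+\eps\sum_{i=1}^NR_i(f,F_i),\\
\partial_tF_i+v\cdot\nabla_xF_i&=\frac1{\eps^2}D_i(F_i,f)+\lambda_\eps\sum_{j=1}^NQ_{ij}(F_i,F_j),
\end{aligned}\right.
\end{equation}
with $\lambda_\eps=\eps^\gamma$. We allow any convergent sequence $\lambda_\eps\ge0$, which amounts to changing the strength of the interaction between heavy particles. The operators $Q_{ij}$ with $i,j\ge1$ do not depend on $\eps$. The cross terms are
\begin{align*}
R_i(f,F)(w)&=\int(f'F'-fF)B_{0i}(z,\sigma)\,dv\,d\sigma,\\
D_i(F,f)(v)&=\int(f'F'-fF)B_{0i}(z,\sigma)\,dw\,d\sigma,
\end{align*}
where $f'=f(w')$, $F'=F(v')$ and
\begin{equation}\label{rule}
z=w-\eps v,\qquad \delta=\frac{|z|\sigma-z}{1+\eps^2/m_i},\qquad w'=w+\delta,\qquad v'=v-\frac{\eps}{m_i}\delta .
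\end{equation}
The involution $(v,w,\sigma)\mapsto(v',w',z/|z|)$ preserves the measure $dv\,dw\,d\sigma$, the kernel, and the energy $|w|^2+m_i|v|^2$.

In these variables the global equilibrium is
\[
M(w)=(2\pi)^{-3/2}\exp(-|w|^2/2),\qquad \mu_i(v)=(m_i/2\pi)^{3/2}\exp(-m_i|v|^2/2).
\]
Let $\Phi(s)=s\log s-s+1$, and let $\mathscr H(F|\mu)=\int\Phi(F/\mu)\mu$, the integral being over phase space. The relative entropy of the mixture $(\mathsf F_0,\dots,\mathsf F_N)$ equals $\eps^2\mathscr H_\eps$, where
\begin{equation}\label{Heps}
\mathscr H_\eps=\frac1{\eps^2}\mathscr H(f|M)+\sum_{i=1}^N\mathscr H(F_i|\mu_i).
\end{equation}
A bound on $\mathscr H_\eps$ thus keeps the gas close to $M$ and leaves the heavy species arbitrarily far from equilibrium.

We shall prove that the limit of \eqref{scaled} is the system
\begin{equation}\label{limit}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla_xu+\nabla_xp=\nu\Delta_xu+\sum_{i=1}^N\kappa_i\int(v-u)F_i\,dv,\qquad \dv_xu=0,\\
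&\partial_tF_i+v\cdot\nabla_xF_i=\frac{\kappa_i}{m_i}\dv_v\Big((v-u)F_i+\frac1{m_i}\nabla_vF_i\Big)+\lambda\sum_{j=1}^NQ_{ij}(F_i,F_j),
\end{aligned}\right.
\end{equation}
where $\lambda=\lim\lambda_\eps$. For $\lambda=0$ this is the Navier--Stokes--Vlasov--Fokker--Planck model of suspensions and sprays \cite{CP,GJV,CKL}. For $\lambda>0$ it is the mixture of \cite{BD} immersed in a viscous fluid.

\subsection{Notations and assumptions on the collision kernel}\label{sec:not}

We make the following assumptions.
\begin{enumerate}
\item[(H1)] $B_{ij}(z,\sigma)=|z|^\gamma b_{ij}(\cos\theta)$, where $\cos\theta=\sigma\cdot z/|z|$, $\gamma\in[0,1]$ and $b_{ij}=b_{ji}$.
\item[(H2)] Each $b_{ij}$ is continuous on $[-1,1]$ and positive almost everywhere.
\item[(H3)] $\lambda_\eps\ge0$ and $\lambda_\eps\to\lambda\in[0,\infty)$.
\end{enumerate}
Hard spheres and cutoff Maxwell molecules are included.

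We write $\Omega_T=(0,T)\times\T^3$, and $B_R$ is the ball of radius $R$ in $\R^3$. Primes refer to collisions, and derivatives of functions of one variable are denoted by dots. For the light gas we use
\begin{gather*}
\av{\phi}=\int\phi M\,dw,\qquad \aav{\Psi}=\int\Psi B_{00}MM_*\,d\sigma\,dw\,dw_*,\\
[\phi]=\phi'+\phi_*'-\phi-\phi_*,\qquad \mathcal L\phi=-\int[\phi]B_{00}M_*\,d\sigma\,dw_*.
\end{gather*}
The orthogonal projection of $L^2(M)$ onto the span of $1,w,|w|^2$ is $\Pi$, and $\phi^\perp=\phi-\Pi\phi$. The Leray projector is $\mathsf P$, and $\mathsf T_n$ is the projection onto the Fourier modes of size at most $n$ in $x$.

We shall use three classical results.
\begin{enumerate}
\item[(C1)] \emph{Spectral gap} \cite{BM}. Let $\tilde B=\min(1,|w-w_*|^\gamma)\,b_{00}(\cos\theta)$. Then
\[
\av{(\phi^\perp)^2}\le C\int[\phi]^2\tilde BMM_*\,d\sigma\,dw\,dw_*\qquad\text{for all }\phi\in L^2(M).
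\]
The angular hypothesis of \cite{BM} follows from (H2) by compactness.
\item[(C2)] \emph{Fredholm alternative} \cite{Gr}. Let $A=w\otimes w-\frac13|w|^2I$. There is a unique matrix field $\hat A\in L^2((1+|w|)^{2\gamma}M)$ with $\mathcal L\hat A=A$ and $\Pi\hat A=0$.
\item[(C3)] \emph{Velocity averaging} \cite{DLM}. Let $H_n(t,x,v)$ be uniformly bounded and supported in a fixed compact set. Assume that $(\partial_t+v\cdot\nabla_x)H_n=\sum_{|a|\le3}\partial_v^a\mathfrak s_{a,n}$, with measures $\mathfrak s_{a,n}$ of bounded mass. Then $\int H_n\varphi\,dv$ is relatively compact in $L^1$ for every $\varphi\in C_c^\infty(\R^3)$.
\end{enumerate}
Statement (C3) is a case of the $L^p$ averaging theorem. Indeed, the right-hand side is $(1-\Delta_{t,x})^{1/4}(1-\Delta_v)^2$ applied to a bounded sequence of $L^p$, for $p>1$ close to $1$.

The coefficients in \eqref{limit} are the positive numbers
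\begin{equation}\label{coef}
\nu=\tfrac1{10}\av{\hat A:A},\qquad \kappa_i=\tfrac13\bar b_i\av{|w|^{2+\gamma}},\qquad\text{where }\ \bar b_i=\int_{\Sp}b_{0i}(\cos\theta)(1-\cos\theta)\,d\sigma.
\end{equation}

\subsection{Novelty of this article}

To our knowledge, neither \eqref{limit} nor its case $\lambda=0$ has been rigorously derived from the Boltzmann equation before, even for small smooth data or short times. We obtain the derivation in the natural class of data, for all times and for every renormalized solution. In particular, it remains valid after a possible loss of regularity of the fluid.

The main difficulty is that each heavy particle undergoes about $\eps^{-2}$ collisions per unit time with a gas whose fluctuations are controlled only by entropy. The product $fF_i$ is not known to be integrable, and $F_i$ has no pointwise bound. Three points of the proof deal with this.
\begin{itemize}
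\item The entropy produced by the cross collisions gives regularity of $\sqrt{F_i}$ in velocity above the scale $\eps$. This leads to strong compactness.
\item The weak limit of the same entropy production identifies both the force on the fluid and the exact dissipation of the limit system.
\item An absorption estimate shows that these collisions carry no flux of mass down from infinitely large values of $F_i$. This removes the defect measure that a limit of renormalized solutions would otherwise contain.
\end{itemize}

\subsection{State of the art and strategy}

For one species, the passage from the solutions of DiPerna and Lions to those of Leray is the goal of the program of Bardos, Golse and Levermore \cite{BGL}. After the work of Lions and Masmoudi \cite{LM}, it was achieved by Golse and Saint-Raymond \cite{GSR1,GSR2}; see also \cite{LevM}.

For mixtures with fixed masses, the perturbative theory of \cite{BD} has been followed by results on the Maxwell--Stefan asymptotics \cite{BB} and on large-amplitude data \cite{KLS}. Expansions of the collision operators for disparate masses go back to \cite{DLD}; see \cite{CD} for spatially homogeneous dust.

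The works closest to ours concern the Vlasov--Navier--Stokes system. Bernard, Desvillettes, Golse and Ricci \cite{BDGR} derived it formally from a binary mixture, and the scaling \eqref{scaled} is modelled on theirs. They take a mass ratio $\eta\ll\eps^2$ and discard collisions between heavy particles, so that neither the diffusion nor the last term of \eqref{limit} appears. Li and Xiong \cite{LX} recently justified that limit for hard spheres and small data, in the range $\eps^3\lesssim\eta\ll\eps^2$. We treat the critical ratio $\eta\sim\eps^2$, at which the heavy species are thermally agitated by the gas.

The proof has four steps.

\medskip\noindent\textbf{Step 1: Estimates for the light gas.}
We show that the squared fluctuation of $f$ is uniformly integrable, and that its moments are compact in $x$. The square-root fluctuation, the relaxation estimate and the use of dispersion are ideas of Golse and Saint-Raymond. We give a short proof that allows for the heavy species.

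\medskip\noindent\textbf{Step 2: Compactness of the heavy species.}
We write the equation for a concave function of $F_i$ and combine velocity averaging with the regularity mentioned above. The decomposition of the renormalized operator and the cancellation lemma are analogues, for unequal masses, of those of Alexandre and Villani \cite{AV1,AV2}.

\medskip\noindent\textbf{Step 3: The limit kinetic equations.}
A truncation of $F_i$ at height $K$ solves the expected equation up to a nonnegative measure. We prove that the mass of this measure tends to zero as $K\to\infty$, and conclude by a chain rule. Measures that vanish at infinite height are familiar from renormalized solutions of elliptic equations \cite{DMOP}.

\medskip\noindent\textbf{Step 4: The limit fluid equation.}
We recover the momentum balance, with the drag force identified in Step 2. Acoustic waves are handled by the compensation argument of Lions and Masmoudi \cite{LM}.

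\subsection{Organisation of the paper}

The results are stated in Section \ref{sec:main}. Sections \ref{sec:gas}, \ref{sec:heavy}, \ref{sec:kin} and \ref{sec:fluid} carry out the four steps in order.

\section{Main results}\label{sec:main}

Let $\Upsilon(X,Y)=(X-Y)\log(X/Y)$, with $\Upsilon(0,0)=0$. The entropy production of \eqref{scaled} is
\[
\mathscr D_\eps=\frac1{4\eps^4}\int\Upsilon(f'f_*',ff_*)B_{00}+\frac1{2\eps^2}\sum_{i=1}^N\int\Upsilon(f'F_i',fF_i)B_{0i}+\lambda_\eps\mathscr D(\mathbf F),
\]
where $\mathbf F=(F_1,\dots,F_N)$ and
\[
\mathscr D(\mathbf F)=\frac14\sum_{i,j=1}^N\int\Upsilon(F_i'F_{j*}',F_iF_{j*})B_{ij}.
\]
These integrals are over all variables except time.

\begin{definition}\label{def:ren}
A \emph{renormalized solution} of \eqref{scaled} is a family $(f,\mathbf F)$ of nonnegative functions on $[0,\infty)\times\T^3\times\R^3$ with the following properties.
\begin{enumerate}
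\item[(a)] The gain and loss terms in the equation for $f$, divided by $1+f$, are locally integrable. The same holds for each $F_i$, with $1+F_i$.
\item[(b)] The equations hold in integral form along almost every characteristic of free transport.
\item[(c)] The mass of each species is constant, and for almost every $t>0$,
\begin{equation}\label{entropy}
\mathscr H_\eps(t)+\int_0^t\mathscr D_\eps\,ds\le\mathscr H_\eps(0).
\end{equation}
\end{enumerate}
\end{definition}

This is the notion of DiPerna and Lions \cite{DL89,DL91}, whose construction gives such solutions whenever $\mathscr H_\eps(0)<\infty$. It is written out for unequal masses, in the whole space, in \cite{LN}. Our proof does not depend on how the solutions are constructed.

For the limit system we use the renormalized formulation introduced for the Fokker--Planck--Boltzmann equation in \cite{DL88}. Set
\[
\mathcal M_i=\partial_t+v\cdot\nabla_x+\frac{\kappa_i}{m_i}(u-v)\cdot\nabla_v-\frac{\kappa_i}{m_i^2}\Delta_v .
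\]

\begin{definition}\label{def:lim}
A pair $(u,\mathbf F)$ is a \emph{global solution} of \eqref{limit} with data $(u^\ini,\mathbf F^\ini)$ if the following hold for every $T>0$.
\begin{enumerate}
\item[(a)] The field $u$ is divergence free and belongs to $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. Each $F_i$ is nonnegative, and
\[
F_i(1+|v|^2+|\log F_i|)\in L^\infty(0,T;L^1),\qquad \nabla_v\sqrt{F_i},\ (v-u)\sqrt{F_i}\in L^2(\Omega_T\times\R^3).
\]
\item[(b)] The first equation of \eqref{limit}, with datum $u^\ini$, holds against all divergence-free test fields in $C_c^\infty([0,\infty)\times\T^3)$.
\item[(c)] For every $\beta\in C^2([0,\infty))$ with $\dot\beta$ compactly supported, the functions $\lambda\dot\beta(F_i)Q^\pm_{ij}(F_i,F_j)$ are locally integrable, and
\begin{equation}\label{renlim}
\mathcal M_i\beta(F_i)=\dot\beta(F_i)\Big(\frac{3\kappa_i}{m_i}F_i+\lambda\sum_{j=1}^NQ_{ij}(F_i,F_j)\Big)-\frac{\kappa_i}{m_i^2}\ddot\beta(F_i)|\nabla_vF_i|^2
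\end{equation}
in the sense of distributions, with datum $\beta(F_i^\ini)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm}
Assume (H1)--(H3). Let $\eps\to0$ along a sequence, and let $(f^\eps,\mathbf F^\eps)$ be any renormalized solutions of \eqref{scaled} such that
\[
\mathscr H_\eps(0)\le C_0
\]
for some finite $C_0$. Then the following hold along a subsequence.
\begin{enumerate}
\item[(i)] The data $F_i^\eps(0)$ converge weakly in $L^1$ to some $F_i^\ini$. The fields $\mathsf P\big(\eps^{-1}\int wf^\eps(0)\,dw\big)$ converge in distributions to some $u^\ini\in L^2$.
\item[(ii)] For every $T>0$,
\[
f^\eps\to M\quad\text{and}\quad F_i^\eps\to F_i\quad\text{strongly in }L^1(\Omega_T\times\R^3),
\]
\[
\frac1\eps\int wf^\eps\,dw\wto u\quad\text{weakly in }L^1(\Omega_T).
\]
\item[(iii)] The pair $(u,\mathbf F)$ is a global solution of \eqref{limit} with data $(u^\ini,\mathbf F^\ini)$ and coefficients \eqref{coef}. If $\lambda=0$, the kinetic equations also hold in distributions without renormalization.
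\item[(iv)] The mass of each $F_i$ is conserved, and for almost every $t>0$,
\begin{equation}\label{free}
\begin{split}
&\frac12\|u(t)\|_{L^2}^2+\sum_{i=1}^N\mathscr H(F_i(t)|\mu_i)+\int_0^t\Big(\nu\|\nabla_xu\|_{L^2}^2+\lambda\mathscr D(\mathbf F)\Big)ds\\
&\qquad+\sum_{i=1}^N\kappa_i\int_0^t\Big\|(v-u)\sqrt{F_i}+\frac2{m_i}\nabla_v\sqrt{F_i}\Big\|_{L^2}^2ds\le\liminf_{\eps\to0}\mathscr H_\eps(0).
\end{split}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(1)] Every datum of finite free energy is reached. Given a divergence-free $u^\ini\in L^2$ and functions $F_i^\ini$ of finite relative entropy, take $f^\eps(0)=M(w-\eps u^\ini(x))$ and $F_i^\eps(0)=F_i^\ini$. Then
\[
\mathscr H_\eps(0)=\tfrac12\|u^\ini\|_{L^2}^2+\sum_i\mathscr H(F_i^\ini|\mu_i),
\]
and \eqref{free} is the Leray-type inequality of \eqref{limit}. Together with the DiPerna--Lions construction, the theorem therefore gives global solutions of \eqref{limit} for all such data, with the quadratic collision operator. Compare \cite{Ma} for local smooth solutions of a spray model with collisions, and \cite{GY} for a linear collision operator.
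\item[(2)] For the unmodified equation \eqref{BE} we have $\lambda_\eps=\eps^\gamma$. Collisions between heavy particles thus disappear for hard potentials, and survive with $\lambda=1$ for Maxwell molecules.
\item[(3)] The velocity diffusivity $\kappa_i/m_i^2$ is the friction rate $\kappa_i/m_i$ divided by the mass. This is Einstein's relation at unit temperature.
\item[(4)] We claim neither a rate nor convergence of the whole sequence. Uniqueness for \eqref{limit} is not known in this class.
\end{enumerate}
\end{remark}

In the rest of the paper we drop the superscript $\eps$ from $f$ and $F_i$. Limits carry a bar, except for $u$. We fix $T>0$ and extract subsequences freely; a diagonal argument then covers all $T$. Constants do not depend on $\eps$.

\section{Estimates for the light gas}\label{sec:gas}

\subsection{Fluctuations and relaxation}

Fix a smooth nondecreasing function $\Gamma$ with $\Gamma(s)=s-1$ for $s\le2$ and $\Gamma$ constant for $s\ge3$. Let $G=f/M$ and
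\begin{gather*}
h=\frac2\eps(\sqrt G-1),\qquad g=\frac{\Gamma(G)}\eps,\qquad E=\frac{\av{\Phi(G)}}{\eps^2},\\
q=\frac{\sqrt{G'G_*'}-\sqrt{GG_*}}{\eps^2},\qquad r_i=\frac{\sqrt{f'F_i'}-\sqrt{fF_i}}{\eps}.
\end{gather*}
We have $|g|\le C\min(|h|,\eps^{-1})$, and $|h|\le C_L|g|$ on $\{G\le L\}$.

Recall that $\Phi(s)\ge(\sqrt s-1)^2$, that $\Upsilon(X,Y)\ge4(\sqrt X-\sqrt Y)^2$, and that $sa\le\Phi(s)+\exp(a)-1$. With \eqref{entropy} these inequalities give
\begin{equation}\label{bounds}
\begin{gathered}
\av{h^2}\le4E,\qquad \|E(t)\|_{L^1_x}+\sum_i\big\|F_i(1+|v|^2+|\log F_i|)(t)\big\|_{L^1}\le C,\\
\int_{\Omega_T}\Big(\aav{q^2}+2\sum_i\int r_i^2B_{0i}\,dv\,dw\,d\sigma\Big)\le\int_0^T\mathscr D_\eps\,dt\le C_0.
\end{gathered}
\end{equation}
In particular $f\to M$ in $L^1(\Omega_T\times\R^3)$ with weight $1+|w|$. Indeed $G-1=\eps h+\eps^2h^2/4$, and the weighted norm of $h^2$ is bounded by the next lemma. The definition of $q$ also gives the identity
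\begin{equation}\label{ident}
[h]=2\eps q-\frac\eps2(h'h_*'-hh_*).
\end{equation}

\begin{lemma}\label{lem:relax}
Almost everywhere in $\Omega_T$,
\begin{equation}\label{relax}
\av{(h^\perp)^2}^{1/2}\le C\eps\big(E+\aav{q^2}^{1/2}\big).
\end{equation}
Moreover $\av{(1+|w|)^2h^2}$, and $\av{(1+|w|)^pg^2}$ for every $p$, are bounded in $L^1(\Omega_T)$.
\end{lemma}

\begin{proof}
The kernel $\tilde B$ of (C1) is bounded and does not exceed $B_{00}$. Hence $hh_*$ and $h'h_*'$ have norm at most $C\av{h^2}$ in $L^2(\tilde BMM_*)$. Now \eqref{relax} follows from \eqref{ident} and (C1). In particular $h^\perp/\eps$ is bounded in $L^1(\Omega_T;L^2(M))$.

From $g^2\le C|g|(|\Pi h|+|h^\perp|)$ and $|g|\le C/\eps$ we get
\[
g^2\le C(\Pi h)^2+C|h^\perp|/\eps,
\]
which bounds all moments of $g^2$.

On the set $\{\log G\le2+|w|^2/8\}$ we have $|h|\le C\eps^{-1}\exp(|w|^2/16)$. There
\[
h^2\le(\Pi h)^2+2|h||h^\perp|\le(\Pi h)^2+C\exp(|w|^2/16)\,|h^\perp|/\eps,
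\]
and the Cauchy--Schwarz inequality bounds all moments of the right-hand side. On the complement, $\Phi(G)\ge G(1+|w|^2/8)$ and $h^2\le4G/\eps^2$. Hence $(1+|w|)^2h^2\le C\Phi(G)/\eps^2$ there.
\end{proof}

By Definition \ref{def:ren}, the function $g$ solves $(\eps\partial_t+w\cdot\nabla_x)g=S$, where
\begin{equation}\label{S}
\begin{split}
S={}&\dot\Gamma(G)\int\big(2q\sqrt{GG_*}+\eps^2q^2\big)B_{00}M_*\,d\sigma\,dw_*\\
&+\frac{\dot\Gamma(G)}M\sum_i\int\big(2\eps r_i\sqrt{fF_i}+\eps^2r_i^2\big)B_{0i}\,dv\,d\sigma .
\end{split}
\end{equation}
Write $\sqrt{G_*}=1+\eps h_*/2$, and use \eqref{bounds}, Lemma \ref{lem:relax} and the Cauchy--Schwarz inequality. We find, for each $R$,
\begin{equation}\label{S2}
S=2\dot\Gamma(G)\sqrt G\int qB_{00}M_*\,d\sigma\,dw_*+O(\eps)\quad\text{in }L^1(\Omega_T\times B_R).
\end{equation}
The first term is bounded in $L^2(\Omega_T\times B_R)$. As $g$ is bounded in $L^2$ and $|g|\le C/\eps$, both $S$ and $gS$ are bounded in $L^1(\Omega_T\times B_R)$. Integration along characteristics gives, for $k=1,2$ and $0<\tau\le1$,
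\begin{equation}\label{shift}
\big\|g^k(t,x,w)-g^k(t-\eps\tau,x-\tau w,w)\big\|_{L^1((\eps\tau,T)\times\T^3\times B_R)}\le C_R\tau .
\end{equation}

\subsection{Uniform integrability and compactness in space}

Write
\[
\Pi h=\rho^\eps+u^\eps\cdot w+\theta^\eps\frac{|w|^2-3}2,\qquad U^\eps=(\rho^\eps,u^\eps,\theta^\eps).
\]
The sequence $U^\eps$ is bounded in $L^\infty_tL^2_x$. We denote its weak limit by $(\bar\rho,u,\bar\theta)$.

\begin{prop}\label{prop:gas}
Let $p\ge0$.
\begin{enumerate}
\item[(i)] The functions $(1+|w|)h^2$, $(1+|w|)^pg^2$ and $(1+|w|)^p(\Pi h)^2$ are uniformly integrable for the measure $M\,dw\,dx\,dt$. Moreover $\av{(1+|w|)(h^\perp)^2}\to0$ in $L^1(\Omega_T)$.
\item[(ii)] If $\Theta$ is $C^1$ near $1$ and $|\Theta|\le C|\Gamma|$, then
\[
\eps^{-1}\Theta(G)-\dot\Theta(1)\Pi h\to0\quad\text{in }L^2\big((1+|w|)^pM\,dw\,dx\,dt\big).
\]
\item[(iii)] $\displaystyle\lim_{n\to\infty}\limsup_{\eps\to0}\|U^\eps-\mathsf T_nU^\eps\|_{L^2(\Omega_T)}=0$.
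\end{enumerate}
\end{prop}

\begin{proof}
(i) We first show that $\av{h^2}$ is uniformly integrable on $\Omega_T$. Fix $R>1$ and $\vartheta,\tau\in(0,1)$.

Where $\eps^2E\ge\vartheta$, we have $g^2\le CE/\vartheta$. Elsewhere we use $g^2\le C(\Pi h)^2+C(h^\perp)^2$. Thus, for $|w|\le R$,
\[
g^2\le C_{R,\vartheta}E+s,\qquad s=C(h^\perp)^2\mathbf 1_{\{\eps^2E<\vartheta\}}.
\]
By \eqref{relax}, $\int_{\Omega_T}\av{s}\le C(\vartheta+\eps^2)$. We insert this bound in \eqref{shift} with $k=2$. For $t>\eps\tau$ we obtain
\[
\av{g^2\mathbf 1_{|w|\le R}}(t,x)\le C_{R,\vartheta}\int_{B_R}E(t-\eps\tau,x-\tau w)\,dw+s_1(t,x),
\]
with $\|s_1\|_{L^1}\le C(\vartheta+\eps^2)+C_R\tau$. The integral is at most $C_{R,\tau}\sup_t\|E(t)\|_{L^1_x}$, so it is uniformly bounded.

The region $|w|>R$ contributes $O(1/R)$ in $L^1$, by Lemma \ref{lem:relax}. The region $t<\eps\tau$ contributes $O(\eps)$. Choosing $R$, then $\vartheta$ and $\tau$, we conclude that $\av{g^2}$ is uniformly integrable. The same is true of $\av{h^2}$, because for large $L$,
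\[
h^2\le C_Lg^2+\frac{C\Phi(G)}{\eps^2\log L}.
\]

By \eqref{relax}, $\av{(h^\perp)^2}$ tends to zero in measure. It is at most $\av{h^2}$, so it tends to zero in $L^1$. Since $(\Pi h)^2\le C(1+|w|)^4\av{h^2}$, it follows that $h^2$ and $g^2$ are uniformly integrable in $(t,x,w)$. The weights are recovered from the higher moments in Lemma \ref{lem:relax}.

(ii) The difference tends to zero in measure, since $G\to1$, $h^\perp\to0$ and $h$ is bounded in $L^2$. It is bounded by $C(|g|+|\Pi h|)$, and we conclude by (i).

(iii) Choose $\varphi\in C_c^\infty(\R^3;\R^5)$ such that $\int\varphi\,\Pi h\,dw=U^\eps$ for all $h$. By (ii) and \eqref{shift} with $k=1$, for $t>\eps\tau$,
\[
U^\eps(t,x)=\int\varphi(w)(\Pi h)(t-\eps\tau,x-\tau w,w)\,dw+O(\tau)+o(1)\quad\text{in }L^1.
\]
The integral is the convolution in $x$ of $U^\eps(t-\eps\tau)$ with a smooth kernel depending on $\tau$. Therefore
\[
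\limsup_{\eps\to0}\|U^\eps(\cdot,\cdot+y)-U^\eps\|_{L^1(\Omega_T)}\le C\tau+C_\tau|y|.
\]
As $\tau$ is arbitrary, the left-hand side tends to zero with $y$. The same holds in $L^2$, because $|U^\eps|^2$ is uniformly integrable. This implies (iii) by mollification.
\end{proof}

\section{Compactness of the heavy species}\label{sec:heavy}

In this section and the next we fix $i\ge1$. We drop this index from $F$, $m$, $\kappa$, $\bar b$, $r$, $D$ and $\mathcal M$, and we write
\[
B=B_{0i}(z,\sigma),\qquad B^0=B_{0i}(w,\sigma),\qquad \delta^0=|w|\sigma-w .
\]
Rotation invariance gives
\begin{equation}\label{moments}
\begin{gathered}
\int\delta^0B^0d\sigma=-\bar b|w|^\gamma w,\qquad \int w\otimes\delta^0B^0M\,dw\,d\sigma=-\kappa I,\\
\int\delta^0\otimes\delta^0B^0M\,dw\,d\sigma=2\kappa I,\qquad 3\kappa=(3+\gamma)\bar b\av{|w|^\gamma}.
\end{gathered}
\end{equation}

\subsection{The renormalized collision operator}

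Let $\mathcal A_R$ be the set of $(v,w,\sigma)$ with $|v|\le R$ or $|v'|\le R$. For fixed $(w,\sigma)$, the map $v\mapsto v'$ is the identity plus a map with Lipschitz constant at most $2\eps^2/m$. So for small $\eps$ with $\eps R\le1$,
\begin{equation}\label{AR}
|z|\le C(1+|w|)\ \text{ on }\mathcal A_R,\qquad \big|\{v:(v,w,\sigma)\in\mathcal A_R\}\big|\le CR^3.
\end{equation}

\begin{lemma}\label{lem:cancel}
We have $\eps^{-2}D(1,f)\to3\kappa/m$ in $L^1(\Omega_T\times B_R)$ for every $R$.
\end{lemma}

\begin{proof}
Put $\eta=\eps^2/m$ and $e=z/|z|$. Then
\[
w'-\eps v=|z|\frac{\eta e+\sigma}{1+\eta}.
\]
When $(e,\sigma)$ is uniformly distributed among pairs with a given angle $\theta$, the direction of $\eta e+\sigma$ is uniformly distributed. Its length is $\ell=1+\eta\cos\theta+O(\eta^2)$, a function of $\theta$ only. Rescaling $|z|$ in the gain term gives
\[
D(1,f)=c_\eta\int f|w-\eps v|^\gamma dw,
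\]
where
\[
c_\eta=\int_{\Sp}b_{0i}(\cos\theta)\Big(\Big(\frac{1+\eta}\ell\Big)^{3+\gamma}-1\Big)d\sigma=(3+\gamma)\bar b\eta+O(\eta^2).
\]
We conclude with the convergence of $f$ to $M$ and \eqref{moments}.
\end{proof}

For a function $\phi(t,x,v)$, let $\|\phi\|_3=\sum_{|a|\le3}\|\partial_v^a\phi\|_{L^\infty}$.

\begin{lemma}\label{lem:weak}
Let $H(t,x,v)$ satisfy $|H|\le K$, and let $\phi$ be supported in $\{|v|\le R\}$. Then
\[
\frac1{\eps^2}\int_{\Omega_T\times\R^3}D(H,f)\phi=\frac\kappa m\int_{\Omega_T\times\R^3}H\Big((u^\eps-v)\cdot\nabla_v\phi+\frac1m\Delta_v\phi\Big)+o(1)\|\phi\|_3,
\]
where the $o(1)$ is uniform in $H$ and $\phi$ for fixed $K$ and $R$.
\end{lemma}

\begin{proof}
By the involution, the left-hand side equals $\eps^{-2}\int Hf(\phi'-\phi)B$, with $\phi'=\phi(t,x,v')$. The integrand is supported in $\mathcal A_R$, where \eqref{AR} applies. We take $\|\phi\|_3=1$ and split
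\[
f=M+\eps Mh+\tfrac14\eps^2Mh^2.
\]

Since $|\phi'-\phi|\le C\eps|z|$, the third term contributes at most $C\eps\int_{\Omega_T}\av{(1+|w|)^2h^2}$, which is $O(\eps)$.

For the second term we use
\[
\frac{\phi'-\phi}\eps=-\frac1m\delta\cdot\nabla_v\phi+O(\eps|z|^2),\qquad \int\delta B\,d\sigma=-\frac{\bar b|z|^\gamma z}{1+\eps^2/m}.
\]
Its contribution is $\frac{\bar b}m\int H\nabla_v\phi\cdot\av{|w|^\gamma wh}+O(\eps)$. Moreover $\bar b\av{|w|^\gamma wh}-\kappa u^\eps\to0$ in $L^2(\Omega_T)$, because $h^\perp\to0$.

For the first term we expand one order further:
\[
\frac{\phi'-\phi}{\eps^2}=-\frac1{m\eps}\delta\cdot\nabla_v\phi+\frac1{2m^2}\delta\otimes\delta:\nabla_v^2\phi+O(\eps|z|^3).
\]
Uniformly for $|v|\le R$,
\[
\bar b\int|z|^\gamma z\,M(z+\eps v)\,dz=-\eps\kappa v+O(\eps^2),\qquad \int\delta\otimes\delta\,BM\,dw\,d\sigma\to2\kappa I.
\]
This gives the remaining two terms.
\end{proof}

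Fix a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $K\ge3$ define
\begin{equation}\label{betaK}
\beta_K(0)=0,\qquad \dot\beta_K(s)=\zeta\Big(\frac{\log s}{\log K}\Big).
\end{equation}
The function $\beta_K$ is bounded, concave, and equal to the identity on $[0,K]$. Its concavity means that
\[
\mathcal B(a,a')=\dot\beta_K(a)(a'-a)-\beta_K(a')+\beta_K(a)\ge0.
\]
Direct algebra gives
\begin{equation}\label{split}
\frac{\dot\beta_K(F)}{\eps^2}D(F,f)=\frac1{\eps^2}D(\beta_K(F),f)+\big(F\dot\beta_K(F)-\beta_K(F)\big)\frac{D(1,f)}{\eps^2}+P_K,
\end{equation}
where
\[
P_K=\frac1{\eps^2}\int f'\,\mathcal B(F,F')B\,dw\,d\sigma\ge0.
\]
For fixed $\eps$ all these terms are locally integrable, and
\begin{equation}\label{eqH}
(\partial_t+v\cdot\nabla_x)\beta_K(F)=\frac{\dot\beta_K(F)}{\eps^2}D(F,f)+\lambda_\eps\dot\beta_K(F)\sum_{j=1}^NQ_{ij}(F,F_j).
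\end{equation}

\begin{lemma}\label{lem:L1}
Fix $K$ and $R$. On $\Omega_T\times B_R$, the functions $\lambda_\eps\dot\beta_K(F)Q_{ij}^\pm(F,F_j)$ are uniformly integrable, and $P_K$ is bounded in $L^1$.
\end{lemma}

\begin{proof}
The loss term is at most $C_{K,R}\int F_j(1+|v_*|)\,dv_*$, which is uniformly integrable by \eqref{bounds}. For the gain term we use the inequality
\[
X\le LY+\frac{\Upsilon(X,Y)}{\log L},\qquad L>1,
\]
and the bound on $\lambda_\eps\int_0^T\mathscr D(\mathbf F)\,dt$.

Now test \eqref{eqH} with a smooth, compactly supported $\phi\ge0$ equal to $1$ on $\Omega_T\times B_R$, and use \eqref{split}. Every term other than $\int\phi P_K$ is bounded, by Lemmas \ref{lem:cancel} and \ref{lem:weak} on a larger time interval. Since $P_K\ge0$, the bound follows.
\end{proof}

\subsection{Regularity in velocity and strong convergence}

Call a compact set $\mathcal K$ of points $(t,x,v,w,\sigma)$ \emph{admissible} if $t\le T$, $w\ne0$ and $B^0>0$ on it. By (H2), admissible sets exhaust the whole space up to a null set. For small $\eps$ we have $B\ge c>0$ on $\mathcal K$, so $r$ is bounded in $L^2(\mathcal K)$. Also, the involution maps $\mathcal K$ into a fixed compact set. Set
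\[
d^\eps=\frac{\sqrt{F'}-\sqrt F}\eps,\qquad c^\eps=\frac{\sqrt{f'}-\sqrt f}\eps,
\]
so that
\begin{equation}\label{rdc}
r=\sqrt{f'}\,d^\eps+\sqrt F\,c^\eps .
\end{equation}

\begin{lemma}\label{lem:dq}
On every admissible set $\mathcal K$,
\[
c^\eps-\tfrac12\sqrt M\,\delta^0\cdot(u^\eps-v)\to0\quad\text{in }L^2(\mathcal K),
\]
and both $d^\eps$ and $\sqrt{f'}\,d^\eps$ are uniformly integrable.
\end{lemma}

\begin{proof}
We have
\[
c^\eps=\frac{\sqrt{M'}-\sqrt M}\eps+\frac12\big(\sqrt{M'}h'-\sqrt Mh\big).
\]
Conservation of energy reads $|w'|^2-|w|^2=\eps\delta\cdot(v+v')$. Hence the first term converges uniformly to $-\frac12\sqrt M\,\delta^0\cdot v$, and
\[
(\Pi h)(w')-(\Pi h)(w)=u^\eps\cdot\delta^0+O(\eps|U^\eps|).
\]
Both $h^\perp(w)$ and $h^\perp(w')$ tend to zero in $L^2(\mathcal K)$, by Proposition \ref{prop:gas} and the involution. This proves the first claim.

By \eqref{bounds} and the involution, $F$ and $F'$ are uniformly integrable on $\mathcal K$. So the product of $\sqrt F$ or $\sqrt{F'}$ with a bounded sequence of $L^2(\mathcal K)$ is uniformly integrable. By \eqref{rdc}, $\sqrt{f'}\,d^\eps$ is uniformly integrable.

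Where $G'\ge1/4$, we have $|d^\eps|\le C\sqrt{f'}\,|d^\eps|$. Where $G'<1/4$, we have $|h'|\ge1/\eps$, so that $|d^\eps|\le(\sqrt F+\sqrt{F'})|h'|$. Thus $d^\eps$ is uniformly integrable too.
\end{proof}

\begin{prop}\label{prop:strong}
Along a subsequence, $F\to\bar F$ almost everywhere and in $L^1(\Omega_T\times\R^3)$ with weight $1+|v|$.
\end{prop}

\begin{proof}
\textbf{Step 1: Translations in $v$.} Let
\[
\varpi_R(y)=\big\|\sqrt F(\cdot,\cdot,\cdot+y)-\sqrt F\big\|_{L^1(\Omega_T\times B_R)}.
\]
Choose $(w_0,\sigma_0)$ with $w_0\ne0$, $B^0>0$ and $\cos\theta\ne1$. The map $z\mapsto|z|\sigma-z$ has Jacobian determinant $\cos\theta-1$. For $\sigma$ near $\sigma_0$, it is therefore a diffeomorphism from a neighbourhood of $w_0$ onto a set containing a fixed ball $\mathcal O$.

In the $L^1$ bound on $d^\eps$, we change variables from $w$ to $z$, and then to $y=|z|\sigma-z$. This gives
\[
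\int_{\mathcal O}\varpi_R\Big(-\frac{\eps y}{m+\eps^2}\Big)dy\le C_R\eps\qquad\text{for every }R.
\]
For $|y_2|\le1$ we have $\varpi_R(y_1-y_2)\le\varpi_{R+1}(y_1)+\varpi_{R+1}(y_2)$. We average this inequality over pairs in the rescaled ball that have a prescribed difference. It follows that $\varpi_R(y)\le C_R\eps$ for all $|y|\le c\eps$. Splitting a longer translation into steps of that size yields
\begin{equation}\label{vreg}
\varpi_R(y)\le C_R(|y|+\eps),\qquad |y|\le1.
\end{equation}
The function $H=\beta_K(F)$ is a Lipschitz function of $\sqrt F$. It therefore satisfies the same estimate, with a constant depending on $K$.

\medskip\noindent\textbf{Step 2: Averages.} By \eqref{split}, \eqref{eqH} and Lemmas \ref{lem:cancel}--\ref{lem:L1},
\[
\Big|\int H\,(\partial_t+v\cdot\nabla_x)\phi\Big|\le C_{K,R}\|\phi\|_3
\]
for test functions supported in $\Omega_T\times B_R$. By the Hahn--Banach and Riesz theorems, (C3) applies to $H$ multiplied by any smooth cutoff. Hence every fixed mollification of $H$ in $v$ is relatively compact in $L^1_\loc$. By Step 1, so is $H$.

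Finally, \eqref{bounds} gives $\|F-H\|_{L^1}\le C/\log K$, as well as a bound on the second moment of $F$. The proposition follows.
\end{proof}

\subsection{The limit of the entropy production}

\begin{prop}\label{prop:flux}
The functions $\nabla_v\sqrt{\bar F}$ and $(v-u)\sqrt{\bar F}$ belong to $L^2(\Omega_T\times\R^3)$. Set
\[
W=(v-u)\sqrt{\bar F}+\frac2m\nabla_v\sqrt{\bar F}.
\]
Then
\begin{equation}\label{rlim}
r\sqrt B\wto-\tfrac12\sqrt{MB^0}\,\delta^0\cdot W\quad\text{weakly in }L^2(\Omega_T\times\R^6\times\Sp).
\end{equation}
\end{prop}

\begin{proof}
The left-hand side of \eqref{rlim} is bounded in $L^2$. It is enough to identify its limit on admissible sets, where $B\to B^0$ uniformly. We use \eqref{rdc}.

Since $\sqrt F\to\sqrt{\bar F}$ strongly in $L^2$, Lemma \ref{lem:dq} gives
\[
\sqrt F\,c^\eps\wto\tfrac12\sqrt{M\bar F}\,\delta^0\cdot(u-v).
\]
The product $(\sqrt{f'}-\sqrt M)d^\eps$ tends to zero in measure and is uniformly integrable. It therefore tends to zero in $L^1$.

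For fixed $(w,\sigma)$, the inverse of $v\mapsto v'$ is $v\mapsto v+\frac\eps m\delta^0+O(\eps^2)$, with Jacobian $1+O(\eps^2)$. Changing variables against a test function, we obtain $d^\eps\to-\frac1m\delta^0\cdot\nabla_v\sqrt{\bar F}$ in distributions.

This proves \eqref{rlim}, with $W$ defined as a distribution. Pairing the limit with functions of $(w,\sigma)$ shows that $W\in L^2$.

For almost every $(t,x)$, the function $(v-u)\sqrt{\bar F}$ belongs to $L^2_v$, and hence so does $\nabla_v\sqrt{\bar F}$. An integration by parts gives
\[
\int|W|^2dv=\int|v-u|^2\bar F\,dv+\frac4{m^2}\int\big|\nabla_v\sqrt{\bar F}\big|^2dv-\frac6m\int\bar F\,dv.
\]
Integration over $\Omega_T$ proves the first assertion.
\end{proof}

\section{The limit kinetic equations}\label{sec:kin}

\subsection{The equation for the truncations}

Fix $K$ and let $H_K=\beta_K(\bar F)$. By Lemma \ref{lem:L1}, $P_K$ converges weakly to a Radon measure $\mathfrak p_K\ge0$ on $[0,\infty)\times\T^3\times\R^3$.

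For almost every $(t,x)$, all the $F_j$ converge in $L^1_v$ with weight $1+|v|$, along a subsequence. Hence $Q_{ij}^\pm(F,F_j)$ converges in $L^1_v$ for almost every $(t,x)$. By the uniform integrability in Lemma \ref{lem:L1},
\[
\lambda_\eps\dot\beta_K(F)Q_{ij}^\pm(F,F_j)\to\lambda\dot\beta_K(\bar F)Q_{ij}^\pm(\bar F,\bar F_j)\quad\text{in }L^1_\loc.
\]
Lemmas \ref{lem:cancel} and \ref{lem:weak} and the strong convergence of $\beta_K(F)$ now allow us to pass to the limit in \eqref{split} and \eqref{eqH}. The result is
\begin{equation}\label{eqHK}
\mathcal MH_K=Z_K+\mathfrak p_K,\qquad Z_K=\dot\beta_K(\bar F)\Big(\frac{3\kappa}m\bar F+\lambda\sum_{j=1}^NQ_{ij}(\bar F,\bar F_j)\Big).
\end{equation}
The initial datum $H_K^\ini$ is the weak limit of $\beta_K(F(0))$. The entropy bound makes $F(0)$ weakly compact in $L^1$, and its limit $F^\ini$ satisfies
\begin{equation}\label{HKin}
\|H_K^\ini-F^\ini\|_{L^1}\le C/\log K.
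\end{equation}

\subsection{Vanishing of the defect}

The next estimate is the key point. It does not involve the operators $Q_{ij}$, whose contribution to the mass balance of $H_K$ we could not control directly.

\begin{prop}\label{prop:defect}
We have $\mathfrak p_K([0,T)\times\T^3\times\R^3)\to0$ as $K\to\infty$.
\end{prop}

\begin{proof}
Write $\beta=\beta_K$. By \eqref{betaK},
\[
\omega:=\sup_ss|\ddot\beta(s)|\le C/\log K,\qquad 0\le\beta(s)-s\dot\beta(s)\le s\mathbf 1_{s>K}.
\]
Let $\phi(v)=\zeta(|v|/R)$. All integrals below include an integration over $\Omega_T$. We estimate
\[
\mathcal P=\int\phi P_K=\frac1{\eps^2}\int f\,\mathcal B(F',F)\,\phi'B,
\]
where the second expression comes from the involution. By \eqref{split} and Lemmas \ref{lem:cancel} and \ref{lem:weak},
\begin{equation}\label{PJ}
\mathcal P\le J+|I_R|+\frac{3\kappa}m\int\bar F\mathbf 1_{\bar F>K}+o(1),
\end{equation}
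where
\[
J=\frac1{\eps^2}\int\dot\beta(F)D(F,f)\phi,\qquad I_R=\frac\kappa m\int H_K\Big((u-v)\cdot\nabla_v\phi+\frac1m\Delta_v\phi\Big).
\]
By Proposition \ref{prop:flux}, $(v-u)\bar F$ is integrable. Hence $I_R\to0$ as $R\to\infty$.

Put $X=f'F'$ and $Y=fF$. The involution exchanges $X$ and $Y$, so
\[
J=\frac1{\eps^2}\int_{X>Y}(X-Y)\big(\dot\beta(F)\phi-\dot\beta(F')\phi'\big)B.
\]
Let $L>1$. On $\{X>LY\}$ we have $X-Y\le\Upsilon(X,Y)/\log L$, and the bracket is at most $1$. This set contributes at most $C/\log L$.

On $\{Y<X\le LY\}$ we have $X-Y\le2\sqrt L\,\eps r\sqrt{fF}$. The bracket is at most
\[
\dot\beta(F)|\phi-\phi'|+\Lambda\phi',\qquad\text{where }\Lambda=\big(\dot\beta(F)-\dot\beta(F')\big)_+.
\]
By the Cauchy--Schwarz inequality and \eqref{bounds},
\begin{equation}\label{J}
J\le\frac C{\log L}+C\sqrt L\,\big(J_1^{1/2}+J_2^{1/2}\big),
\end{equation}
where
\[
J_1=\frac1{\eps^2}\int fF\dot\beta(F)^2|\phi-\phi'|^2B,\qquad J_2=\frac1{\eps^2}\int fF\Lambda^2\phi'B.
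\]

To bound $J_1$, we use $f\le2M+\eps^2Mh^2$, the estimate $|\phi-\phi'|\le\min(1,C\eps|z|/R)$, and \eqref{AR}. The term with $2M$ is at most $CR^{-2}$. Since $F\dot\beta(F)\le K^2$, the other term is at most $C_{K,R}\,\eps\int\av{(1+|w|)^2h^2}$. Thus
\[
J_1\le CR^{-2}+o(1).
\]

To bound $J_2$, suppose that $\Lambda>0$, so that $F<F'$. On $[F,F']$, the function $y(s)=\dot\beta(s)-\dot\beta(F')$ decreases from $\Lambda$ to $0$, and $F|\dot y|\le\omega$. Therefore
\[
F\Lambda^2=2F\int_F^{F'}y|\dot y|\,ds\le2\omega\int_F^{F'}y\,ds=2\omega\,\mathcal B(F',F).
\]
It follows that $J_2\le2\omega\mathcal P$, and so
\[
C\sqrt L\,J_2^{1/2}\le\tfrac12\mathcal P+CL\omega.
\]

We insert these bounds in \eqref{J} and \eqref{PJ}, and absorb $\frac12\mathcal P$, which is finite. Letting $\eps\to0$ and then $R\to\infty$, we obtain
\[
\mathfrak p_K([0,T)\times\T^3\times\R^3)\le\frac C{\log L}+\frac{CL}{\log K}+C\int\bar F\mathbf 1_{\bar F>K}.
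\]
Here $C$ is independent of $K$ and $L$. The choice $L=\sqrt{\log K}$ ends the proof.
\end{proof}

\subsection{Proof of the renormalized formulation}

Let $\beta$ be as in Definition \ref{def:lim}, and take $K$ so large that $\dot\beta=0$ on $[K,\infty)$. Then $\beta(H_K)=\beta(\bar F)$.

The function $H_K$ is bounded, and $\nabla_vH_K\in L^2$ by Proposition \ref{prop:flux}. We show in Lemma \ref{lem:visc}, independently of this section, that $u\in L^2(0,T;H^1)$. The vector field $(v,\frac\kappa m(u-v))$ therefore belongs to $L^1_tW^{1,1}_\loc$. For such a field and a bounded function, the commutator between transport and mollification tends to zero in $L^1_\loc$ \cite[Lemma II.1]{DLode}.

Denote mollification in $(x,v)$ at scale $s$ by a superscript. Equation \eqref{eqHK} gives
\[
\mathcal MH_K^s=Z_K^s+\mathfrak p_K^s+o(1)\qquad\text{as }s\to0,
\]
with the last term in $L^1_\loc$. The function $H_K^s$ is smooth in $(x,v)$ and of bounded variation in $t$, so the chain rule applies to $\beta(H_K^s)$. The contribution of $\mathfrak p_K^s$, including any jumps, is a measure bounded by $\|\dot\beta\|_\infty\mathfrak p_K^s$. Since $\nabla_vH_K^s\to\nabla_vH_K$ in $L^2$, the limit $s\to0$ yields
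\[
\mathcal M\beta(\bar F)=\dot\beta(H_K)Z_K-\frac\kappa{m^2}\ddot\beta(H_K)|\nabla_vH_K|^2+\mathfrak e_K,\qquad |\mathfrak e_K|\le\|\dot\beta\|_\infty\mathfrak p_K,
\]
with datum $\beta(H_K^\ini)$. The first two terms on the right do not depend on $K$, and they form the right-hand side of \eqref{renlim}. Letting $K\to\infty$, with Proposition \ref{prop:defect} and \eqref{HKin}, proves \eqref{renlim}.

If $\lambda=0$, we can also let $K\to\infty$ directly in \eqref{eqHK}, because $(v-u)\bar F\in L^1$. This gives the kinetic equation in distributions.

\section{The limit fluid equation}\label{sec:fluid}

Let $\chi=\mathbf 1_{\{|w|\le\eps^{-1/4}\}}$ and
\[
\tilde u=\av{w\chi g},\qquad \tilde\pi=\tfrac13\av{|w|^2\chi g}.
\]
Both are bounded in $L^\infty_tL^2_x$, also at $t=0$. By Proposition \ref{prop:gas}(ii), $\tilde u-u^\eps\to0$ in $L^2(\Omega_T)$.

The field $\tilde u$ is close to the true momentum. More precisely,
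\begin{equation}\label{mom}
\Big|\frac1\eps\int wf\,dw-\tilde u\Big|\le C\eps^{1/2}(1+E).
\end{equation}
Indeed, for $|w|\le\eps^{-1/4}$ we have $|G-1-\Gamma(G)|\le C\Phi(G)$. For larger $w$ we use $|w|(G+1)\le C\Phi(G)+C\exp(|w|^2/4)$. Together with Proposition \ref{prop:strong} and the weak compactness of $F_i(0)$, estimate \eqref{mom} proves parts (i) and (ii) of Theorem \ref{thm}.

Taking moments in the equation for $g$ gives
\begin{align}
\partial_t\tilde u+\frac1\eps\nabla_x\tilde\pi+\dv_x\frac{\av{A\chi g}}\eps&=\frac{\av{w\chi S}}\eps,\label{momeq}\\
\eps\partial_t\tilde\pi+\tfrac13\dv_x\av{w|w|^2\chi g}&=\tfrac13\av{|w|^2\chi S}.\label{eneq}
\end{align}

\subsection{The drag force and the stress}

\begin{lemma}\label{lem:drag}
The sequence $\eps^{-1}\av{|w|^2\chi S}$ is bounded in $L^1(\Omega_T)$, and
\[
\frac{\av{w\chi S}}\eps\wto\sum_{i=1}^N\kappa_i\int(v-u)\bar F_i\,dv\quad\text{weakly in }L^1(\Omega_T).
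\]
\end{lemma}

\begin{proof}
Let $\varsigma(w)$ be $|w|^2$ or a component of $w$, and insert \eqref{S} in $\eps^{-1}\av{\varsigma\chi S}$. Since $|\varsigma\chi|\le\eps^{-1/2}$, the terms with $q^2$ and $r_i^2$ are $O(\eps^{1/2})$ in $L^1$.

\medskip\noindent\textbf{Collisions within the gas.}
Write $\dot\Gamma(G)\sqrt G=1+\eps a$. The term linear in $q$ is
\[
\frac2\eps\aav{\varsigma\chi q}+2\aav{\varsigma\chi\big(a+\tfrac12h_*+\tfrac12\eps ah_*\big)q}.
\]
The function $q$ is even under exchange of the two particles and odd under the collision involution. Hence $\aav{\varsigma q}=0$, and the first term tends to zero by the Gaussian decay of $M$.

By Proposition \ref{prop:gas}(ii), $a-\frac12\Pi h\to0$ in $L^2$ with any polynomial weight. By part (i) of the same proposition, $h^\perp\to0$ with weight $1+|w|$. Next,
\[
\aav{\varsigma^2\eps^2a^2h_*^2}\le C\av{(1+|w|)^5\eps^2a^2}\av{(1+|w|)h^2}.
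\]
This tends to zero in $L^1(\Omega_T)$, because the first factor is bounded and tends to zero in measure, while the second is uniformly integrable.

Up to $o(1)$ in $L^1$, there remains
\[
\aav{\varsigma\,(\Pi h+(\Pi h)_*)q}=\tfrac12\aav{(\varsigma+\varsigma_*)(\Pi h+(\Pi h)_*)q}.
\]
This vanishes, since the factor in front of $q$ is invariant under collisions.

\medskip\noindent\textbf{Collisions with a heavy species.}
In the notation of Section \ref{sec:heavy}, the term linear in $r$ is
\[
2\int\Big(\varsigma\chi\dot\Gamma(G)\sqrt G\sqrt{MFB}\Big)\,r\sqrt B\,dv\,dw\,d\sigma.
\]
The function in parentheses converges locally in measure to $\varsigma\sqrt{M\bar FB^0}$. Its square is at most $C(1+|w|)^5M(1+|v|)F$, which converges in $L^1$. The convergence therefore holds strongly in $L^2$.

By \eqref{rlim}, the term converges weakly in $L^1(\Omega_T)$. For $\varsigma=w$, its limit is, by \eqref{moments},
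\[
-\int w\,(\delta^0\cdot W)\sqrt{\bar F}\,MB^0\,dv\,dw\,d\sigma=\kappa\int W\sqrt{\bar F}\,dv=\kappa\int(v-u)\bar F\,dv.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:stress}
In $L^1(\Omega_T)$,
\[
\frac{\av{A\chi g}}\eps=u^\eps\otimes u^\eps-\tfrac13|u^\eps|^2I-2\aav{\hat Aq}+o(1).
\]
\end{lemma}

\begin{proof}
The cutoff $\chi$ can be removed, because $|g|\le C/\eps$. Write $g=h+\eps n$ and $k=\Pi h$. We have $|n|\le C|h||g|$ everywhere, and $n=h^2/4$ on $\{G\le2\}$. By Proposition \ref{prop:gas}, $(1+|w|)^2(n-k^2/4)$ is uniformly integrable and tends to zero in measure. Hence
\[
\av{An}=\tfrac14\av{Ak^2}+o(1).
\]

By the symmetry of $\mathcal L$ and \eqref{ident},
\[
\frac{\av{Ah}}\eps=-\frac{\aav{\hat A[h]}}\eps=-2\aav{\hat Aq}+\frac12\aav{\hat A(h'h_*'-hh_*)}.
\]
The last expression is a bounded quadratic form of $h\in L^2(M)$. This follows from the Cauchy--Schwarz inequality, since $\hat AB_{00}\in L^2(MM_*)$ by (C2). We may therefore replace $h$ by $k$ in it, with an error $o(1)$ in $L^1(\Omega_T)$.

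As $[k]=0$, we have $k'k_*'-kk_*=-\frac12[k^2]$, and the quadratic form equals $\frac14\av{Ak^2}$. Finally,
\[
\tfrac12\av{Ak^2}=u^\eps\otimes u^\eps-\tfrac13|u^\eps|^2I.\qedhere
\]
\end{proof}

Let $\bar q$ be the weak limit of $q$ in $L^2$. It has the same symmetries as $q$.

\begin{lemma}\label{lem:visc}
We have $\dv_xu=0$ and $u\in L^2(0,T;H^1)$. With $\Sigma=\nabla_xu+(\nabla_xu)^{\mathsf T}$,
\[
2\aav{\hat A\bar q}=\nu\Sigma,\qquad \aav{\bar q^2}\ge\frac\nu2|\Sigma|^2.
\]
\end{lemma}

\begin{proof}
The weak limit of $g$ is $\bar g=\bar\rho+u\cdot w+\bar\theta(|w|^2-3)/2$. By \eqref{S2},
\[
w\cdot\nabla_x\bar g=2\int\bar qB_{00}M_*\,d\sigma\,dw_*.
\]
For each Fourier mode in $x$, both sides belong to $L^2((1+|w|)^{-\gamma}M)$. We may therefore pair them with $1$ and with $\hat A$.

The first pairing gives $\dv_xu=2\aav{\bar q}=0$. By uniqueness in (C2), $\hat A$ is even, symmetric, traceless and equivariant under rotations. Hence
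\[
\av{\hat A_{jk}A_{ln}}=\nu\big(I_{jl}I_{kn}+I_{jn}I_{kl}-\tfrac23I_{jk}I_{ln}\big),
\]
and the second pairing gives $\nu\Sigma=2\aav{\hat A\bar q}\in L^2$. Since $\|\Sigma\|_{L^2}^2=2\|\nabla_xu\|_{L^2}^2$, the field $u$ belongs to $L^2(0,T;H^1)$.

For $\phi=\hat A:\Sigma$ we compute
\[
\aav{[\phi]\bar q}=-4\aav{\phi\bar q}=-2\nu|\Sigma|^2,\qquad \aav{[\phi]^2}=4\av{\phi\mathcal L\phi}=8\nu|\Sigma|^2.
\]
The Cauchy--Schwarz inequality gives the last claim.
\end{proof}

\subsection{Acoustic waves and the convection term}

Write $\tilde u=\mathsf P\tilde u+\nabla_x\psi$. By \eqref{momeq} and Lemmas \ref{lem:drag} and \ref{lem:stress}, each Fourier coefficient of $\mathsf P\tilde u$ is bounded in $W^{1,1}(0,T)$. With Proposition \ref{prop:gas}(iii), this gives
\[
\mathsf P\tilde u\to u\ \text{ strongly},\qquad \nabla_x\psi\wto0\ \text{ weakly},\qquad\text{in }L^2(\Omega_T).
\]
To pass to the limit in $u^\eps\otimes u^\eps$, it remains to show that $\dv_x(\nabla_x\psi\otimes\nabla_x\psi)$ tends to zero against divergence-free test fields. By Proposition \ref{prop:gas}(iii), it suffices to do so for $\psi_n=\mathsf T_n\psi$ with $n$ fixed.

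Let $\pi_n=\mathsf T_n\tilde\pi$. By Proposition \ref{prop:gas}(ii), $\frac13\av{w|w|^2\chi g}-\frac53\tilde u\to0$ in $L^2$. Equations \eqref{momeq} and \eqref{eneq} then give
\[
\eps\partial_t\nabla_x\psi_n+\nabla_x\pi_n\to0,\qquad \eps\partial_t\pi_n+\tfrac53\Delta_x\psi_n\to0\qquad\text{in }L^1(\Omega_T).
\]
The functions $\nabla_x\psi_n$ and $\pi_n$ are uniformly bounded. It follows that
\[
\dv_x(\nabla_x\psi_n\otimes\nabla_x\psi_n)=\nabla_x\Big(\frac12|\nabla_x\psi_n|^2-\frac3{10}\pi_n^2\Big)-\frac35\eps\partial_t(\pi_n\nabla_x\psi_n)+o(1),
\]
with the last term in $L^1$. The right-hand side tends to zero against divergence-free test fields, including those that do not vanish at $t=0$.

We can now pass to the limit in \eqref{momeq}, using Lemmas \ref{lem:drag}--\ref{lem:visc}. We obtain the first equation of \eqref{limit}. Its datum is the weak limit of $\mathsf P\tilde u(0)$, which is $u^\ini$ by \eqref{mom}. Together with Section \ref{sec:kin}, this proves part (iii) of Theorem \ref{thm}.

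\subsection{The free energy inequality}

Conservation of mass passes to the limit by Proposition \ref{prop:strong}. To prove \eqref{free}, we multiply \eqref{entropy} by a continuous, compactly supported function $\alpha(t)\ge0$, integrate in time, and take the lower limit of each term.

For $0<\vartheta<1$, Taylor's formula gives
\[
\frac{\Phi(G)}{\eps^2}\ge\frac{g^2}{2(1+\vartheta)}\mathbf 1_{\{|G-1|\le\vartheta\}}.
\]
The function $g\mathbf 1_{\{|G-1|\le\vartheta\}}$ converges weakly to $\bar g$, and $\av{\bar g^2}\ge|u|^2$. As $\vartheta$ is arbitrary,
\[
\liminf_{\eps\to0}\int\alpha E\,dx\,dt\ge\frac12\int\alpha|u|^2\,dx\,dt.
\]
Fatou's lemma and the almost everywhere convergence of the $F_i$ handle $\mathscr H(F_i|\mu_i)$ and $\lambda_\eps\mathscr D(\mathbf F)$.

The other two terms of $\mathscr D_\eps$ dominate the integrals of $\aav{q^2}$ and of $2\sum_ir_i^2B_{0i}$. By weak lower semicontinuity and Lemma \ref{lem:visc},
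\[
\liminf_{\eps\to0}\int_{\Omega_t}\aav{q^2}\ge\nu\int_0^t\|\nabla_xu\|_{L^2}^2\,ds.
\]
In the same way, \eqref{rlim} and \eqref{moments} give, for each heavy species,
\[
\liminf_{\eps\to0}2\int r^2B\ge\frac12\int(\delta^0\cdot W)^2MB^0=\kappa\int_0^t\|W\|_{L^2}^2\,ds,
\]
where the first two integrals are over $\Omega_t\times\R^6\times\Sp$. Since $\alpha$ is arbitrary, \eqref{free} holds for almost every $t$. The proof of Theorem \ref{thm} is complete.\qed

\end{document}
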